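\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{df}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathbf{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
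\DeclareMathOperator{\Nrd}{Nrd}

\title{Equidistribution of geodesic packets in torsion homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Duke's theorem in the homology of arithmetic hyperbolic surfaces and $3$-manifolds. Among traces $t$ with essentially fundamental discriminant which split at two auxiliary primes, all but $O(R^\delta)$ of those with $|t|\le R$ have the following property: each packet of closed geodesics of trace $t$ is equidistributed in the non-Eisenstein homology modulo $p^e$. Here $\delta>0$ is arbitrary, and no class is assumed to lift to characteristic zero. The main ingredients are a uniform spectral gap for sums of Hecke translates of a cohomology class and a large sieve for non-congruence characters. As applications, geodesics of real trace generate the non-Eisenstein homology whenever they exist, and $p$-adic families have toric periods which are units.
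\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Periods along tori are one of the main ways to extract arithmetic information from the cohomology of an arithmetic group. Little is known about them for groups of positive defect, such as $\GL_2$ and its inner forms over an imaginary quadratic field. There a mod $p$ class need not lift to characteristic zero \cite{CV19}, and classical points need not be dense \cite{CM09} in the eigenvarieties of \cite{Eme06}, \cite{Han17}, \cite{Fu21}. The analytic theory of $L$-functions is therefore unavailable. For $\GL_n$ over a CM field, Scholze \cite{Sch15} and Fu \cite{Fu21} reach these classes through the boundary of a unitary Shimura variety. A general closed arithmetic hyperbolic $3$-manifold does not occur in such a boundary. It contains no totally geodesic surface either, and the natural cycles left to work with are its closed geodesics.

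We show in this article that the closed geodesics attached to a \emph{single} quadratic field are equidistributed in homology modulo $p^e$, for all fields in a natural family apart from a very sparse set. In particular they detect every non-Eisenstein torsion class.

For definite quaternion algebras a toric period is a sum of values at points. Non-vanishing modulo $p$ then follows from equidistribution of these points, as in Vatsal \cite{Vat03} and Burungale--Hida--Tian \cite{BHT17}. Closed geodesics are equidistributed too, by Duke's theorem \cite{Duk88}, but this does not control their homology classes modulo $p$. The results on those classes that we know of average over all geodesics of bounded length \cite{PS87} or, in the analogous question of Mazur and Rubin on modular symbols, over all denominators \cite{LS19}, \cite{CN22}. In characteristic zero, see \cite{Nor22}, \cite{CN24} for geodesics on modular curves and \cite{KM90}, \cite{BMM17} for the span of special cycles. Bekki and Sakamoto \cite{BS26} prove that hyperbolic cycles of all discriminants together generate the ordinary homology of modular curves with coefficients.

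Let $D$ be a quaternion algebra over a number field $F$ which is split at exactly one archimedean place, and let $\Gamma$ be a torsion-free congruence subgroup of $\SL_1(D)$ as in \S\ref{notation}. This covers modular curves, Shimura curves, Bianchi manifolds and closed arithmetic hyperbolic $3$-manifolds. Let $p$ be any prime, and let $\m$ be a maximal ideal of the Hecke algebra of residue characteristic $p$. We assume that $\m$ is non-Eisenstein in the weak sense that $T_\fl\not\equiv\deg T_\fl \pmod \m$ for infinitely many primes $\fl$. We fix two such primes $\fl_1,\fl_2$.

If $t$ is the trace of an element of $\Gamma$ and $|t|>2$, the conjugacy classes of trace $t$ are divided into \emph{packets}. These are the orbits of class groups of the norm one torus of $E_t=F(\sqrt{t^2-4})$. We say that $t$ is \emph{split} at $\fl$ if $X^2-tX+1$ has two distinct roots modulo $\fl$. A set of traces is \emph{fundamental} if the discriminant of $E_t$ is as large as possible up to a factor $|t|^{o(1)}$ (Definition \ref{fund}). Over $\Q$, the traces with $t^2-4$ squarefree form such a set.

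We collect some counting results in \S\ref{counting}. In \S\ref{gaps} we translate one cohomology class at both $\fl_1$ and $\fl_2$. Having two primes produces far more characters than the volume of the manifold on which they live (Theorem \ref{gap}).

\begin{thm}
Let $0\neq\chi\in H^1(\Gamma,\Z/p^e)_\m$. For every $n$ there are $n^2$ independent Hecke translates of $\chi$ defined on a congruence subgroup of index $e^{O(n)}$. The Laplacian twisted by any non-zero linear combination of them is bounded below by a positive constant independent of $n$.
\end{thm}

In \S\ref{sieve} we show that a large family of characters with such a gap must oscillate on the geodesics belonging to any $R^\delta$ fundamental traces of size $R$. The geodesics of one trace have density $1/2$ among all geodesics, in the logarithmic sense. Any $R^\delta$ traces give density strictly above $1/2$, which is the range where Gromov's random groups collapse \cite{Gro93}. Our argument adapts that mechanism, with Linnik's basic lemma \cite{Lin68}, \cite{ELMV12} in place of randomness. We deduce the main theorem in \S\ref{equi}.

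\begin{thm}\label{main}
Let $\cT$ be a fundamental set of traces, all split at $\fl_1$ and $\fl_2$, and let $A=H_1(\Gamma,\Z/p^e)_\m$. For every $\delta>0$ there is $c>0$ with the following property. Apart from $O(R^\delta)$ exceptions with $|t|\le R$, for every $t\in\cT$, every packet $\cP$ of trace $t$ and every $x\in A$,
\[
\left|\frac{\#\{\gamma\in\cP : [\gamma]=x\}}{\#\cP}-\frac1{\#A}\right|\le(\log|t|)^{-c}.
\]
\end{thm}

One can take $\cT$ to contain a positive proportion of all traces (Lemma \ref{traces}). Since the exceptional set is so small, the theorem also applies to thin sets of traces. The case of most interest is that of real traces in dimension three, treated in \S\ref{app}. The corresponding geodesics have no rotational part. They are special cycles in the sense of Kudla and Millson (see \cite{KM90}, \cite{Chr26}), and they can exist only if $F$ is quadratic over a totally real field. If $F$ is imaginary quadratic, their fields $E_t$ are CM.

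\begin{thm}\label{real}
Suppose that $F$ has a complex place and is quadratic over a totally real field. Then $H_1(\Gamma,\Z_p)_\m$ is generated by closed geodesics of real trace. More precisely, there are $\gg R$ real traces $t$ with $|t|\le R$, for $R$ large, such that each packet of trace $t$ generates $H_1(\Gamma,\Z_p)_\m$.
\end{thm}

No totally geodesic surface is required. We also show that non-Eisenstein $p$-adic families have toric periods which are units, whether or not they have classical points (Corollary \ref{family}).

Theorem \ref{real} was motivated by the problem of attaching Galois representations to torsion classes on all quaternion algebras over an imaginary quadratic field \cite{CV19}. We do not solve that problem. Theta lifts and relative trace formulas involve sums of periods over whole class groups, and our method does not control such sums modulo $p$. We also do not know whether the exceptional set in Theorem \ref{main} can be removed.

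\section{Notation}\label{notation}

Let $v_0$ be the archimedean place where $D$ splits, and let $\kappa=[F_{v_0}:\R]\in\{1,2\}$. We write $|\cdot|$ for the usual absolute value on $F_{v_0}$ and $\Nm$ for the absolute norm of an ideal. Let $G=\SL_1(D)$ and let $\cO$ be a maximal order of $D$. Let $K=\prod_v K_v$ be an open subgroup of $G(\A_f)\cap\widehat\cO^\times$ such that $\Gamma=G(F)\cap K$ is torsion-free. By strong approximation, $G(F)$ is dense in $G(\A_f)$. The letter $\Delta$ always denotes a congruence subgroup of $\Gamma$. We refer to \cite{MR03}, \cite{Voi21} for quaternion algebras and their orders.

Let $\Sigma$ be a finite set of primes outside which $K_\fl=\SL_2(\cO_{F,\fl})$ and $\Nm\fl>3$. For $\fl\notin\Sigma$ with uniformizer $\varpi$, let $T_\fl$ be the Hecke operator of $\mathrm{diag}(\varpi,\varpi^{-1})$. These operators act on $H^1(\Gamma,\Z/p^e)$ and dually on homology. We fix $\m$ and distinct $\fl_1,\fl_2\notin\Sigma$ as in the introduction. We write $a_1,a_2\in G(\A_f)$ for the diagonal matrices just mentioned at these two primes.

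The group $\Gamma$ is a lattice acting on the hyperbolic space $\HH$ of dimension $\kappa+1$. Fix $o\in\HH$ and put $\ell(g)=d(o,go)$, so that $|\tr g|\le 2e^{\ell(g)/2}$. A ball of radius $r$ contains $O(e^{\kappa r})$ points of $\Gamma o$. The traces of elements of $\Gamma$ are algebraic integers whose conjugates away from $v_0$ lie in $[-2,2]$. They are therefore uniformly separated in $F_{v_0}$, and $O(Y^\kappa)$ of them have absolute value at most $Y$, for $Y\ge1$.

Write $\mathbf e(x)=e^{2\pi ix}$. For a character $\psi:\Delta\to\Q/\Z$, let $W(\Delta,\psi)$ be the space of functions $s:\HH\to\C$ such that $s(\gamma z)=\mathbf e(\psi(\gamma))s(z)$ for $\gamma\in\Delta$, with $s$ and $\nabla s$ square integrable on $\Delta\backslash\HH$. Norms $\|s\|$ are taken with respect to the probability measure, so they do not change when $\Delta$ is made smaller. The bottom of the spectrum of the twisted Laplacian is
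\[
\lambda(\Delta,\psi)=\inf_{0\neq s\in W(\Delta,\psi)}\|\nabla s\|^2/\|s\|^2 .
\]

We use two standard spectral facts. The first is the uniform spectral gap for congruence subgroups \cite{GJ78}, \cite{JL70}: there is $C_0$ such that
\begin{equation}\label{poincare}
\Big\|f-\int f\Big\|\le C_0\|\nabla f\| \qquad\text{for all $\Delta$ and all } f\in W(\Delta,0).
\end{equation}
The second is the decay of spherical functions. Let $I_r$ be the operator of integration over balls of radius $r$. For $\lambda>0$ there is $c_1=c_1(\lambda)\in(0,\kappa/2)$ such that, on the part of the spectrum in $[\lambda,\infty)$ of any twisted Laplacian,
\begin{equation}\label{ball}
\|I_r\|\ll_\lambda e^{(\kappa-c_1)r}.
\end{equation}
We fix a ball $b$ about $o$ of radius at most $1$ which is disjoint from its $\Gamma$-translates.

Throughout, $R$ is a large parameter and $L=\log R$. Implied constants and the terms $o(1)$ may depend on $\Gamma$, $\m$, $e$, $\fl_1$, $\fl_2$, $\cT$ and $\delta$, but not on $\Delta$.

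\section{Counting results}\label{counting}

Let $\alpha\in\Gamma$ have trace $t$ with $|t|>2$. Then $\alpha$ translates its axis in $\HH$ by $2\log|t|+O(1)$, and $F(\alpha)\simeq E_t$ is a field. Write $(t^2-4)=\ff_t^2\fd_t$, where $\fd_t$ is the relative discriminant of $E_t/F$.

\begin{df}\label{fund}
A set $\cT$ of such traces is fundamental if $\Nm\fd_t\ge|t|^{2\kappa-o(1)}$ as $|t|\to\infty$ in $\cT$. We put $\cT(R)=\{t\in\cT : R/2<|t|\le R\}$.
\end{df}

We fix a fundamental set $\cT$. Since $\Nm(t^2-4)\ll|t|^{2\kappa}$, we have $\Nm\ff_t\le R^{o(1)}$ for $t\in\cT(R)$.

Let $T\subset G$ be the centralizer of $\alpha$. For $\tau\in T(\A_f)$ write $\tau=xk$ with $x\in G(F)$ and $k\in K$. Then $x^{-1}\alpha x=k\alpha k^{-1}$ lies in $\Gamma$, and its conjugacy class $\alpha^\tau$ depends only on $\tau$. Two elements $x,x'$ give the same class exactly when $x'\in T(F)x\Gamma$. Hence $\tau\mapsto\alpha^\tau$ induces an injection on the finite abelian group
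\[
C_\alpha=T(F)\backslash T(\A_f)/(T(\A_f)\cap K).
\]

\begin{df}
The packet of $\alpha$ is the set of conjugacy classes $\{\alpha^\tau:\tau\in C_\alpha\}$.
\end{df}

\begin{lem}\label{size}
A packet of trace $t\in\cT(R)$ has at least $R^{\kappa-o(1)}$ elements.
\end{lem}

\begin{proof}
Let $E=F(\alpha)$ and let $\sigma$ generate $\mathrm{Gal}(E/F)$. The image of $C_\alpha$ in the class group $\mathrm{Cl}(E)$ contains $\mathrm{Cl}(E)^{1-\sigma}$. The index of this subgroup is the number of $\sigma$-invariant classes. By Chevalley's formula this number is $O(2^{\omega})=R^{o(1)}$, where $\omega$ counts the primes dividing $\fd_t$.

The place $v_0$ splits in $E$, and the other archimedean places are real and become complex. So $\alpha$ and $\cO_F^\times$ generate a subgroup of finite index in $\cO_E^\times$, and the regulator of $E$ is $O(L)$. The Brauer--Siegel theorem in fixed degree gives $\#\mathrm{Cl}(E)\ge(\Nm\fd_t)^{1/2-o(1)}$.
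\end{proof}

\begin{lem}\label{cusp}
Let $t\in\cT(R)$ and let $\rho$ be sufficiently large in terms of $\Gamma$. At most $R^{\kappa+o(1)}e^{-\kappa\rho}$ conjugacy classes of trace $t$ have an axis which leaves the $\rho$-neighbourhood of $\Gamma o$.
\end{lem}

\begin{proof}
There are no such classes if $\Gamma$ is cocompact. Otherwise $G=\SL_2$, and $F$ is $\Q$ or imaginary quadratic. The geodesic then reaches height $\gg e^\rho$ in one of the finitely many cusps. Move this cusp to $\infty$ by an element of $\SL_2(F)$. There is a fixed integer $N$ such that the conjugated lattice has entries in $N^{-1}\cO_F$ and contains the translations by $N\cO_F$.

The axis of $\left(\begin{smallmatrix}x&*\\ y&*\end{smallmatrix}\right)$ reaches height $|t^2-4|^{1/2}/(2|y|)$. So our class has a representative with $0<|y|\ll Re^{-\rho}$, and there are $O(R^\kappa e^{-\kappa\rho})$ choices for $y$. Given $t$ and $y$, the class is determined by $x$ modulo $Ny$. The integer $Nx$ is a root of $X^2-NtX+N^2$ modulo $Ny$. The number of such roots is $O(\Nm\ff_t)$ times the number of divisors of $Ny$, hence is at most $R^{o(1)}$.
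\end{proof}

The next statement is a form of Linnik's basic lemma \cite{Lin68}, \cite{ELMV12} in which the two discriminants may differ.

\begin{lem}\label{basic}
Let $t,t'\in\cT(R)$, let $|s|\le R^2$ and let $\rho\ge0$. There are at most $R^{o(1)}e^{2\kappa\rho}$ non-commuting pairs $(\alpha,\beta)\in\Gamma^2$ with
\[
\tr\alpha=t,\qquad\tr\beta=t',\qquad\tr(\alpha^{-1}\beta)=s,
\]
such that both axes pass within distance $\rho$ of $o$.
\end{lem}

\begin{proof}
Fix one such pair and put
\[
\theta=\tr(\alpha\beta\alpha^{-1}\beta^{-1})-2=t^2+t'^2+s^2-tt's-4.
\]
Non-commuting loxodromic elements of a discrete group have no common fixed point, so $\theta\neq0$. Thus $1,\alpha,\beta,\alpha\beta$ is a basis of an order $\cO'$ of $D$ with reduced discriminant $(\theta)$. Its multiplication table depends only on $t,t',s$.

We first count pairs up to $\Gamma$-conjugacy. By the Skolem--Noether theorem, any other pair is $g^{-1}(\alpha,\beta)g$ with $g\in D^\times$, and then $g\cO g^{-1}\supset\cO'$. The group $F^\times\Gamma$ has finite index in the normalizer of $\cO$. So it is enough to count the maximal orders containing $\cO'$. This is a local problem, with a unique solution at $\fq$ unless $\fq\mid\theta$ and $D$ is split at $\fq$.

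At such a prime let $f=v_\fq(\ff_t)$. The maximal orders containing $\alpha$ are the vertices of the Bruhat--Tits tree within distance $f$ of a path, which is a vertex, an edge or an apartment. Two vertices containing $\cO'$ are at distance at most $v_\fq(\theta)$, because their intersection is an Eichler order containing $\cO'$. Projecting to the path, we find at most $(v_\fq(\theta)+1)\Nm\fq^{3f}$ vertices. The product over all $\fq$ is at most $\Nm\ff_t^3$ times the number of divisors of $\theta$, which is $R^{o(1)}$.

It remains to count the $\gamma\in\Gamma$ such that $\gamma o$ lies within $\rho$ of both axes. Choose coordinates in which $\alpha$ fixes $0,\infty$ and $\beta$ fixes $x,y$, with $|x|\le|y|$. A matrix computation gives
\[
\theta=(t^2-4)(t'^2-4)\,\frac{xy}{(x-y)^2}.
\]
The non-zero integer $\theta$ is bounded away from $v_0$, so $|\theta|\gg1$. Hence $|y/x|\ll R^4$. The axis of $\beta$ therefore projects onto a segment of the axis of $\alpha$ of length $\log|y/x|=O(L)$. The point $\gamma o$ lies within $2\rho$ of this segment, which leaves $O(Le^{2\kappa\rho})$ choices for $\gamma$.
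\end{proof}

\begin{lem}\label{diam}
Every point of $\Gamma o$ lies within $O(1+\log[\Gamma:\Delta])$ of $\Delta o$.
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$, and let $f,f'$ be the indicator functions of the images of $b$ and $\gamma b$ in $\Delta\backslash\HH$. By \eqref{poincare} and \eqref{ball},
\[
\int (I_rf)f'\,d\vol=\frac{\vol(b)^2\vol(\text{ball of radius }r)}{\vol(\Delta\backslash\HH)}+O(e^{(\kappa-c_1)r}).
\]
This is positive once $r$ exceeds a fixed multiple of $1+\log[\Gamma:\Delta]$.
\end{proof}

\section{Spectral gaps for Hecke translates}\label{gaps}

Consider the cohomology at infinite level
\[
V=\varinjlim_\Delta\mathrm{Hom}(\Delta,\Q/\Z).
\]
The group $G(F)$ acts by $(x\psi)(\gamma)=\psi(x^{-1}\gamma x)$. A class defined on $\Delta$ is fixed by $\Delta$, so this extends to a smooth action of $G(\A_f)$. The quantity $\lambda(\Delta,\psi)$ is awkward under sums of characters, and we replace it by the following one.

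\begin{df}
For $\psi\in V$, let $\cE(\psi)$ be the infimum of
\[
\|\nabla s\|+\big\|1-|s|\big\|
\]
over all representatives of $\psi$ on congruence subgroups $\Delta$ and all $s\in W(\Delta,\psi)$ with $|s|\le1$.
\end{df}

\begin{lem}\label{energy}
Let $\psi,\psi'\in V$ and $g\in G(\A_f)$.
\begin{enumerate}
\item $\cE(\psi\pm\psi')\le\cE(\psi)+\cE(\psi')$ and $\cE(g\psi)=\cE(\psi)$.
\item $\cE(\psi)\le(1+2C_0)\lambda(\Delta,\psi)^{1/2}$ for any representative of $\psi$ on $\Delta$.
\item If $\psi\neq0$, then $\cE(\psi)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For the inequality in (1), pass to a common level and use the functions $ss'$ and $s\overline{s'}$. For the invariance, note that $g\psi=x\psi$ for some $x\in G(F)$, and $x$ is an isometry of $\HH$.

Let $s\in W(\Delta,\psi)$ satisfy $\|s\|=1$ and $\|\nabla s\|\le\varepsilon$. By \eqref{poincare}, $|s|$ is within $C_0\varepsilon$ of its mean, and so $\|1-|s|\|\le2C_0\varepsilon$. The truncation $\tilde s=s/\max(1,|s|)$ then satisfies
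\begin{equation}\label{trunc}
|\tilde s|\le1,\qquad\|\nabla\tilde s\|\le\varepsilon,\qquad\|s-\tilde s\|\le2C_0\varepsilon,\qquad\|1-|\tilde s|\|\le2C_0\varepsilon .
\end{equation}
This proves (2).

For (3) we use the uniqueness of almost invariant vectors, an argument familiar from the theory of strongly ergodic actions \cite{Sch80}, \cite{AE12}. Suppose that $s,s'\in W(\Delta,\psi)$ are orthonormal and have gradients of norm at most $\varepsilon$. By \eqref{trunc}, the $\Delta$-invariant function $\tilde s\,\overline{\tilde s'}$ has mean $O(\varepsilon)$, gradient of norm at most $2\varepsilon$, and norm $1-O(\varepsilon)$. This contradicts \eqref{poincare} when $\varepsilon$ is at most some $\varepsilon_0$ depending only on $C_0$. So at each level the spectral subspace for $[0,\varepsilon_0^2]$ has dimension at most one.

If $\lambda(\Delta,\psi)<\varepsilon_0^2$ for some $\Delta$, it follows that $\lambda(\Delta,\psi)$ is an eigenvalue. It is positive, because $\psi$ is non-zero on $\Delta$. The same eigenfunction spans the spectral subspace at every level $\Delta'\subset\Delta$, so $\lambda(\Delta',\psi)=\lambda(\Delta,\psi)$. In every case $\mu=\inf_\Delta\lambda(\Delta,\psi)^{1/2}$ is positive. Any $s$ in the definition of $\cE(\psi)$ satisfies $\|\nabla s\|\ge\mu(1-\|1-|s|\|)$, whence $\cE(\psi)\ge\min(1,\mu)$.
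\end{proof}

We regard $\Z/p^e$ as a subgroup of $\Q/\Z$. For $i=1,2$, write $G_i=G(F_{\fl_i})$ and $K_i=K_{\fl_i}$, and let $B_i\subset K_i$ be the upper triangular subgroup.

\begin{lem}\label{moved}
For $0\neq\chi\in H^1(\Gamma,\Z/p^e)_\m$ there are $b_1\in B_1$ and $b_2\in B_2$ such that $(b_1-1)(b_2-1)a_1a_2\chi\neq0$ in $V$.
\end{lem}

\begin{proof}
First, $H^1(\Gamma,\Z/p^e)_\m$ injects into $V$. Indeed, a character of $\Gamma$ which dies in $V$ extends continuously to $K$. It is trivial on the perfect group $K_1$, so $T_{\fl_1}$ acts on it by $\deg T_{\fl_1}$. It follows that
\begin{equation}\label{hecke}
(T_{\fl_1}-\deg T_{\fl_1})(T_{\fl_2}-\deg T_{\fl_2})\chi\neq0\quad\text{in }V.
\end{equation}

The group $a_iK_ia_i^{-1}$ is a maximal subgroup of $G_i$ and does not contain $B_i$, so together they generate $G_i$. Suppose that the lemma fails, and put $y=a_1a_2\chi$. For each $b_2$, the vector $(b_2-1)y$ is fixed by $B_1$ and by $a_1K_1a_1^{-1}$, hence by $G_1$. So for each $g_1\in G_1$, the vector $(g_1-1)y$ is fixed by $B_2$ and by $a_2K_2a_2^{-1}$, hence by $G_2$. The product of the augmentation ideals of $G_1$ and $G_2$ therefore kills $y$. It is a two-sided ideal of $\Z[G_1\times G_2]$, so it kills $\chi$ as well. This contradicts \eqref{hecke}.
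\end{proof}

Put $a_{ij}=a_1^ia_2^j$ and
\[
K(n)=\bigcap_{0\le i,j\le n}a_{ij}Ka_{ij}^{-1},\qquad\Delta_n=G(F)\cap K(n).
\]
Then $\log[\Gamma:\Delta_n]=O(n)$. Choose $y_{ij}\in G(F)\cap a_{ij}K$. For a character $\chi$ of $\Gamma$, the formula $\chi_{ij}(\gamma)=\chi(y_{ij}^{-1}\gamma y_{ij})$ defines a character of $\Delta_n$ which represents $a_{ij}\chi\in V$.

\begin{thm}\label{gap}
Let $\chi\in H^1(\Gamma,\Z/p^e)_\m$ have order $N>1$. There is $\lambda>0$ such that, for every $n$ and every non-zero $(c_{ij})\in(\Z/N)^{n^2}$,
\[
\lambda\Big(\Delta_n,\sum_{1\le i,j\le n}c_{ij}\chi_{ij}\Big)\ge\lambda .
\]
\end{thm}

\begin{proof}
Let $\psi$ denote the sum, and let $(i,j)$ be lexicographically maximal with $c_{ij}\neq0$. Choose $b_1,b_2$ for the class $c_{ij}\chi$ as in Lemma \ref{moved}, and put
\[
g_1=a_1^{i-1}b_1a_1^{1-i},\qquad g_2=a_2^{j-1}b_2a_2^{1-j}.
\]
Since $B_1\subset a_1^{-k}K_1a_1^k$ for all $k\ge0$, the element $g_1$ fixes $a_{i'j'}\chi$ whenever $i'<i$. Likewise $g_2$ fixes it whenever $j'<j$. Hence, in $V$,
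\[
(g_1-1)(g_2-1)\psi=a_{i-1,j-1}\,\xi,\qquad\text{where }\xi=(b_1-1)(b_2-1)a_1a_2(c_{ij}\chi)\neq0 .
\]
Lemma \ref{energy} gives $0<\cE(\xi)\le4\cE(\psi)\le4(1+2C_0)\lambda(\Delta_n,\psi)^{1/2}$. The class $\xi$ depends only on $c_{ij}\in\Z/N$, so this bound is uniform.
\end{proof}

\section{A large sieve for non-congruence characters}\label{sieve}

\begin{thm}\label{large}
Let $0<\delta\le1/2$ and $\lambda>0$. There is $c>0$ such that the following holds for large $R$. Put $M=\lceil R^\delta\rceil$, and suppose given:
\begin{itemize}
\item a congruence subgroup $\Delta$ and a set $S\subset\Delta$ of pairwise non-conjugate elements, whose traces lie in a subset of $\cT(R)$ of size $M$, and whose axes lie in the $cL$-neighbourhood of $\Delta o$;
\item a finite set $J$ of characters of $\Delta$ such that $\lambda(\Delta,\psi-\psi')\ge\lambda$ for all $\psi\neq\psi'$ in $J$;
\item a probability measure $\pi$ on $J$ such that $\pi(\psi)\le R^{-2\kappa}$ for all $\psi$.
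\end{itemize}
Then
\[
\sum_{\alpha\in S}\Big|\sum_{\psi\in J}\pi(\psi)\,\mathbf e(\psi(\alpha))\Big|\le MR^{\kappa-c}.
\]
\end{thm}

\begin{proof}
Let $c_1=c_1(\lambda)$ be as in \eqref{ball}, and put
\[
\eta=\frac{c_1\delta}{2\kappa}\le\frac18,\qquad c=\frac{\eta}{10\kappa},\qquad\rho=cL,\qquad h=\frac{\log M}{\kappa}.
\]
Note that $e^{4\kappa\rho}=R^{2\eta/5}$.

\emph{Step 1: cutting the geodesics.} After conjugating in $\Delta$, we may assume that the axis of each $\alpha\in S$ passes within $\rho$ of $o$. Start at the point of the axis nearest to $o$ and move in the direction of translation. Choose $u,w\in\Delta$ so that $uo$ and $uwo$ lie within $\rho$ of the points reached after distances $L-h$ and $L+h$. Since $\alpha$ translates by $2L+O(1)$, we obtain a factorization in $\Delta$,
\[
\alpha=uwv,\qquad\ell(u),\ell(v)\le L-h+2\rho+O(1),\qquad\ell(w)\le r:=2h+2\rho .
\]
Fix one such factorization for each $\alpha$. Let $B\subset\Delta$ be the symmetric set of all elements satisfying the bound for $\ell(u)$ and $\ell(v)$. Then
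\begin{equation}\label{sizes}
\#B\ll R^\kappa M^{-1}e^{2\kappa\rho}\le R^\kappa,\qquad\#B\cdot e^{\kappa r}\ll MR^{\kappa+2\eta/5}.
\end{equation}

\emph{Step 2: each of $uw$ and $wv$ nearly determines $\alpha$.} Suppose that $\alpha,\beta\in S$ have the same $uw$ or the same $wv$. Then $\alpha^{-1}\beta$ or $\alpha\beta^{-1}$ is a product of two elements of $B$. These two elements have the same trace $s$, and so $|s|\ll e^{L-h+2\rho}$. There are $M^2$ choices for $(\tr\alpha,\tr\beta)$ and $O(R^\kappa M^{-1}e^{2\kappa\rho})$ choices for $s$. By Lemma \ref{basic}, at most $MR^{\kappa+2\eta/5+o(1)}$ such pairs do not commute.

On the other hand, each $\alpha$ commutes with only $O(1)$ elements of $S$. Indeed, its centralizer in $\Gamma$ is cyclic, the lengths of closed geodesics are bounded below, and all elements of $S$ have length $2L+O(1)$. So after discarding $MR^{\kappa-3\eta/5+o(1)}$ elements of $S$, we may assume that each value of $uw$, and each value of $wv$, occurs at most $R^\eta$ times.

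\emph{Step 3: fixing the middle factor.} For $g\in B$ let
\[
x_g=\big(\pi(\psi)^{1/2}\,\mathbf e(\psi(g))\big)_{\psi\in J}\in\C^J .
\]
Let $X$ be the $J\times B$ matrix with these unit vectors as columns. Let $U_w$ be the diagonal unitary matrix with entries $\mathbf e(\psi(w))$. For $\alpha=uwv$, the inner sum in the theorem is $\langle U_wx_u,x_{v^{-1}}\rangle$, which is an entry of $X^*U_wX$.

Let $\Xi(w)$ be the total contribution of the $\alpha$ with middle factor $w$. Then $\Xi(w)=\tr(Y_wX^*U_wX)$ for a matrix $Y_w$ whose non-zero entries have modulus one. By Step 2 there are at most $R^\eta$ of them in each row and in each column, so $Y_w$ has operator norm at most $R^\eta$. Put $P=(XX^*)^{1/2}$. Then $\tr P^2=\#B$, and $X$ is the product of $P$ and a partial isometry. H\"older's inequality for Schatten norms gives
\begin{equation}\label{holder}
\Xi(w)\le R^\eta\|PU_wP\|_1\le R^\eta\,\|P^{1/2}\|_4^2\,\|P^{1/2}U_wP^{1/2}\|_2=R^\eta\big(\#B\cdot Q(w)\big)^{1/2},
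\end{equation}
where
\[
Q(w)=\tr(U_w^*PU_wP)=\sum_{\psi,\psi'\in J}|P_{\psi\psi'}|^2\,\mathbf e\big(\psi'(w)-\psi(w)\big).
\]
The second inequality in \eqref{holder} is the usual comparison of fidelity with affinity in quantum information theory. Note that $Q(w)\ge0$ for every $w\in\Delta$.

\emph{Step 4: averaging over the middle factor.} Put
\[
k(w)=\vol\{(z,z')\in b\times b : d(z,wz')\le r+2\}.
\]
This weight is non-negative, and it equals $\vol(b)^2$ when $\ell(w)\le r$. For a character $\psi$ of $\Delta$, let $s$ be the $\psi$-equivariant extension of the indicator function of $b$. Then
\[
\sum_{w\in\Delta}k(w)\,\mathbf e(\psi(w))=\int_{\Delta\backslash\HH}(I_{r+2}s)\,\overline s\,d\vol .
\]
This is always $O(e^{\kappa r})$. By \eqref{ball} it is $O(e^{(\kappa-c_1)r})$ if $\lambda(\Delta,\psi)\ge\lambda$. Therefore
\[
\sum_{\ell(w)\le r}Q(w)\ll e^{\kappa r}\Big(e^{-c_1r}\,\#B+\sum_{\psi\in J}P_{\psi\psi}^2\Big).
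\]
For the diagonal terms we have $P_{\psi\psi}^2\le(P^2)_{\psi\psi}=\pi(\psi)\,\#B\ll R^{-\kappa}$. As $P$ has rank at most $\#B$, we also have $\tr P\le\#B$. Hence $\sum_\psi P_{\psi\psi}^2\ll R^{-\kappa/2}\#B$. Both $R^{-\kappa/2}$ and $e^{-c_1r}$ are at most $R^{-4\eta}$, so
\[
\sum_{\ell(w)\le r}Q(w)\ll R^{-4\eta}\,e^{\kappa r}\,\#B .
\]
There are $O(e^{\kappa r})$ values of $w$. By \eqref{holder}, the Cauchy--Schwarz inequality and \eqref{sizes},
\[
\sum_w\Xi(w)\ll R^{-\eta}\,\#B\cdot e^{\kappa r}\ll MR^{\kappa-3\eta/5}.
\]
Each element discarded in Step 2 contributes at most $1$. Since $c<3\eta/5$, the theorem follows.
\end{proof}

\section{Equidistribution of packets}\label{equi}

The splitting condition lets us read the Hecke translates of \S\ref{gaps} inside a single packet.

\begin{lem}\label{pattern}
Let $\alpha\in\Gamma$ have trace $t$, where $|t|>2$ and $t$ is split at $\fl_1$ and $\fl_2$. There are $\tau_1,\tau_2\in C_\alpha$ with the following property. For every $n$ and every $\tau\in C_\alpha$, the class $\alpha^\tau$ has a representative $\beta\in\Delta_n$ such that
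\[
\chi_{ij}(\beta)=\chi\big(\alpha^{\tau\tau_1^i\tau_2^j}\big)\qquad(0\le i,j\le n)
\]
for every character $\chi$ of $\Gamma$.
\end{lem}

\begin{proof}
The eigenvalues of $\alpha$ are distinct modulo $\fl_1$ and modulo $\fl_2$. So there is $k_0\in K$ such that $k_0^{-1}\alpha k_0$ is diagonal at both primes. In particular $k_0^{-1}\alpha k_0\in K(n)$ for all $n$. Put $\tau_i=k_0a_ik_0^{-1}\in T(\A_f)$.

Given $\tau\in T(\A_f)$, write $\tau k_0=xk$ with $x\in G(F)$ and $k\in K(n)$. Then $\beta=x^{-1}\alpha x=k(k_0^{-1}\alpha k_0)k^{-1}$ lies in $\Delta_n$ and represents $\alpha^\tau$. Moreover
\[
\tau\tau_1^i\tau_2^j=xk\,a_{ij}k_0^{-1}\in xa_{ij}K=xy_{ij}K,
\]
so $y_{ij}^{-1}\beta y_{ij}$ represents $\alpha^{\tau\tau_1^i\tau_2^j}$.
\end{proof}

\begin{lem}\label{atom}
Let $N\ge2$ and $2\nu\le n^2$. A sum of $\nu$ independent, uniformly chosen standard basis vectors of $(\Z/N)^{n^2}$ takes any given value with probability at most $(8\nu/n^2)^{\nu/2}$.
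\end{lem}

\begin{proof}
We may assume that the value $y$ has support of size at most $\nu$. Choose the vectors one after another. Call a step new if the index chosen lies outside the support of $y$ and has not been chosen before. If the sum is $y$, the index of each new step must be chosen again later. So at least $\nu/2$ steps are not new. Given the earlier steps, a step fails to be new with probability at most $2\nu/n^2$. The union bound gives $2^\nu(2\nu/n^2)^{\nu/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\delta\le1/2$. The characters of $A$ are the classes $\chi\in H^1(\Gamma,\Z/p^e)_\m$. Fix one of order $N>1$, and for a packet $\cP$ put
\[
\mu(\cP)=\frac1{\#\cP}\sum_{\gamma\in\cP}\mathbf e(\chi(\gamma)).
\]
Take $\lambda$ from Theorem \ref{gap}, then $c$ from Theorem \ref{large}, and put $c'=c/(30\kappa)$. We claim that for large $R$, fewer than $M=\lceil R^\delta\rceil$ traces $t\in\cT(R)$ have a packet with $|\mu(\cP)|>L^{-c'}$. The theorem follows from this claim by summing over dyadic ranges and applying Fourier inversion on $A$.

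Suppose that there are $M$ such traces $t$, and choose such a packet $\cP_t$ for each. Put
\[
n=\lceil L^{3/4}\rceil,\qquad\nu=\lceil10\kappa L/\log L\rceil .
\]
Let $\pi$ be the law of a sum of $\nu$ independent, uniformly chosen characters among the $\chi_{ij}$ with $1\le i,j\le n$, and let $J$ be its support. By Theorem \ref{gap}, the $\chi_{ij}$ form a basis of a free $\Z/N$-module, and $\lambda(\Delta_n,\psi-\psi')\ge\lambda$ for $\psi\neq\psi'$ in $J$. For large $R$ we have $8\nu\le L$, so Lemma \ref{atom} gives
\[
\pi(\psi)\le L^{-\nu/4}\le R^{-2\kappa}.
\]

Represent each class of each $\cP_t$ by an element $\beta\in\Delta_n$ as in Lemma \ref{pattern}. Put
\[
f(\beta)=\frac1{n^2}\sum_{1\le i,j\le n}\mathbf e(\chi_{ij}(\beta)),\qquad\text{so that}\qquad f(\beta)^\nu=\sum_{\psi\in J}\pi(\psi)\,\mathbf e(\psi(\beta)).
\]
Translation by $\tau_1^i\tau_2^j$ permutes the packet. Hence the mean of $f$ on $\cP_t$ is $\mu(\cP_t)$. By Jensen's inequality and Lemma \ref{size},
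\begin{equation}\label{lower}
\sum_t\sum_{\beta\in\cP_t}|f(\beta)|^\nu\ge\sum_t\#\cP_t\,|\mu(\cP_t)|^\nu\ge MR^{\kappa-o(1)}L^{-c'\nu}=MR^{\kappa-c/3-o(1)}.
\end{equation}

By Lemma \ref{cusp}, all but $MR^{\kappa-c/2+o(1)}$ of the elements $\beta$ have their axis within $cL/2$ of $\Gamma o$. Since $n=o(L)$, Lemma \ref{diam} shows that these axes lie within $cL$ of $\Delta_no$. Theorem \ref{large} applies to these elements, and $|f|\le1$ on the others. So the left side of \eqref{lower} is at most
\[
MR^{\kappa-c}+MR^{\kappa-c/2+o(1)}.
\]
This is a contradiction for large $R$.
\end{proof}

\section{Applications to real traces and to $p$-adic families}\label{app}

We first check that there are many traces to which Theorem \ref{main} applies. Let $F_0$ be either $F$ itself or, when $v_0$ is complex, a totally real subfield of index two. Let $\kappa_0=\kappa/[F:F_0]$ be the local degree of $F_0$ below $v_0$. We choose $\fl_1,\fl_2$ so that the primes of $F_0$ below them have norm greater than $3$ and do not lie below $\Sigma$.

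\begin{lem}\label{traces}
There is a fundamental set $\cT\subset\cO_{F_0}$ of traces of $\Gamma$, split at $\fl_1$ and $\fl_2$, such that $\#\cT(R)\gg R^{\kappa_0}$ for large $R$. For $t\in\cT$, no prime of $\Sigma$ splits in $E_t$.
\end{lem}

\begin{proof}
Let $\fq$ be a prime of $F_0$ below $\Sigma$. The field $F_{0,\fq}$ has at least three quadratic extensions. Choose one which is not contained in any $F_v$ with $v\mid\fq$. Its compositum with $F_v$ embeds in $D_v$. An element of norm one which is close enough to $1$, and different from $1$, then lies in $K_v$ for each $v\mid\fq$. The trace map on $G(F_v)$ is a submersion at non-central elements. So every $t$ in a suitable non-empty open subset of $\cO_{F_0,\fq}$ is the trace of an element of each $K_v$, and $F_v(\sqrt{t^2-4})$ is a field. Below $\fl_1$ and $\fl_2$ we require $t\equiv x+x^{-1}$ with $x\not\equiv0,\pm1$. Together these conditions hold on a congruence class in $\cO_{F_0}$.

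Consider the $t$ in this class with $R/2<|t|\le R$ whose other archimedean conjugates have absolute value at most $1$. After multiplication by a suitable unit, this region has comparable dimensions in all directions. So there are $\gg R^{\kappa_0}$ such $t$. For an ideal $\fa$ of $F_0$, the number of them with $\fa^2\mid t\pm2$ is $O(R^{\kappa_0}/\Nm\fa^2)$. Discard those for which this happens with $\Nm\fa>L$, which removes $O(R^{\kappa_0}/L)$ elements. For the others, the squarefree part of $(t^2-4)$ in $F_0$ has norm $\gg R^{2\kappa_0}/L^4$. Hence $\Nm\fd_t\gg R^{2\kappa}/L^8$.

It remains to show that these $t$ are traces of $\Gamma$ when $R$ is large. No place ramified in $D$ splits in $E_t$, so there is $\alpha\in G(F)$ of trace $t$. By the local conditions there is $x\in(D\otimes\A_f)^\times$ with $x^{-1}\alpha x\in K$. We may multiply $x$ on the left by $(F(\alpha)\otimes\A_f)^\times$, and on the right by $\cO_v^\times$ for $v\notin\Sigma$. By class field theory and the norm theorem for $D$, the norms from $F(\alpha)\otimes\A_f$ and $\Nrd(D^\times)$ together generate a subgroup of index two in $\A_f^\times$. The other coset contains a unit at any prime ramified in $E_t$. There is such a prime outside $\Sigma$, because $\Nm\fd_t$ is large. So we may assume that $\Nrd(x)\in\Nrd(D^\times)$. By strong approximation $x\in gK$ for some $g\in D^\times$, and then $g^{-1}\alpha g\in\Gamma$.
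\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Take $\cT$ from Lemma \ref{traces} with $F_0$ totally real. Apply Theorem \ref{main} with $e=1$ and $\delta=1/2$. For all but $O(R^{1/2})$ traces in $\cT(R)$, each packet maps onto $H_1(\Gamma,\FF_p)_\m$. By Nakayama's lemma it generates $H_1(\Gamma,\Z_p)_\m$.
\end{proof}

Finally, suppose that $D$ is split above $p$ and that $K_p=\prod_{v\mid p}K_v$ is pro-$p$. Let $B_p\subset K_p$ be the upper triangular subgroup. Let $\Lambda$ be a complete Noetherian local $\Z_p$-algebra with finite residue field $\FF$, and let $\omega:B_p\to\Lambda^\times$ be a continuous character. Families of weight $\omega$ in Hida theory are classes with coefficients in the module of measures
\[
\mathbf D_\omega=\Lambda[[K_p]]\,\widehat\otimes_{\Lambda[[B_p]]}\,\Lambda(\omega).
\]
Since $\omega$ is residually trivial, the total mass gives a $K_p$-invariant map $\mathbf D_\omega\to\FF$. The period of a class $\Phi\in H^1(\Gamma,\mathbf D_\omega)$ along $\gamma\in\Gamma$ is the element
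\[
\Phi(\gamma)\in\mathbf D_\omega/(\gamma-1)\mathbf D_\omega .
\]
We call it a \emph{unit} if some continuous $\Lambda$-linear functional sends it to $1$. It then remains non-zero at every point of $\mathrm{Spec}\,\Lambda$, in characteristic $0$ or $p$.

\begin{cor}\label{family}
Suppose that the image $\varphi$ of $\Phi$ in $H^1(\Gamma,\FF)$ is a non-zero element of $H^1(\Gamma,\FF)_\m$. Let $\cT$ be as in Lemma \ref{traces}, and let $\delta>0$. For all but $O(R^\delta)$ traces $t\in\cT(R)$, the period $\Phi(\gamma)$ is a unit for a proportion at least $1-1/p-o(1)$ of the classes $\gamma$ in each packet of trace $t$. If $F$ is imaginary quadratic and $F_0=\Q$, all the fields $E_t$ here are CM.
\end{cor}

\begin{proof}
Let $\gamma$ have trace $t\in\cT$, and let $Z\simeq\Z_p$ be the closure of $\gamma^\Z$ in $K_p$. Any prime $v\mid p$ lies in $\Sigma$, so $F_v(\gamma)$ is a field. The group $Z$ embeds in its elements of norm one, and only $\pm1$ among these have an eigenline over $F_v$. Hence $Z\times B_p$ acts freely on $K_p$.

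A free action of a profinite group on a profinite set admits a continuous section. So $K_p\simeq Z\times Y\times B_p$ for a profinite set $Y$, and $\mathbf D_\omega\simeq\Lambda[[Z\times Y]]$. The total mass on $Z\times Y$ is a $\gamma$-invariant functional $\mathbf D_\omega\to\Lambda$ which lifts $\mathbf D_\omega\to\FF$. Thus $\Phi(\gamma)$ is a unit whenever $\varphi(\gamma)\neq0$. The kernel of $\varphi$ has index at least $p$ in $H_1(\Gamma,\FF_p)_\m$, and Theorem \ref{main} gives the stated proportion.
\end{proof}

\end{document}
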